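\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\fol}{\mathcal{F}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Av}{Av}

\title[Finiteness for leaves of foliations on spheres]{Finiteness for the leaves of singular Riemannian foliations on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the principal leaves of the closed singular Riemannian foliations of the round sphere $\s^n$ fall into finitely many diffeomorphism types, and that each is the product of a torus and a manifold with finite fundamental group. If there is no torus factor, the basic polynomials are generated in degrees bounded in terms of $n$ alone. The general case is obtained from this one by an isometric torus action on a leaf space.
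\end{abstract}

\maketitle

\section{Introduction}

The orbits of compact connected groups of isometries of a round sphere are governed by two facts from Lie theory. Such a group is the product of a semisimple group and a central torus, and $\mathrm{SO}(n+1)$ has only finitely many conjugacy classes of connected semisimple subgroups.

A \emph{singular Riemannian foliation} has the geometry of an orbit decomposition, but no group. The foliations of round spheres are the local models for all others \cite{MR19}. Many of them are inhomogeneous \cite{Rad14}, and they have been classified only in special cases (cf.\ \cite{LW16}). One would therefore like to know how far their leaves resemble orbits; see \cite[Problem 4.8]{GWY19} for one form of this question. For a closed foliation of a compact, simply connected manifold, Galaz-Garc\'ia and Radeschi \cite{GGR15} proved that a principal leaf has nilpotent fundamental group. Khalili Samani and Radeschi \cite{KR22} proved that it is a nilpotent space, and described the non-abelian part of this group. These restrictions leave room for infinitely many leaves in each dimension.

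Our main result shows that on a round sphere the list is finite.

\begin{maintheorem}\label{T:finite}
For each $n$, the principal leaves of the closed singular Riemannian foliations of the round sphere $\s^n$ fall into finitely many diffeomorphism types. Each is diffeomorphic to a product $T^b\times L'$ with $\pi_1(L')$ finite. Furthermore, every leaf is a smooth bundle over a torus, with fiber in a finite list depending only on $n$.
\end{maintheorem}

The closest earlier results that we know of are the finiteness theorems of Tapp \cite{Tap02} for Riemannian submersions with non-collapsed base, and of Krannich, Lytchak and Radeschi \cite{KLR25} for isoparametric foliations, which have codimension one. Both allow more general ambient manifolds. Theorem \ref{T:finite} has no hypothesis on the codimension or on the leaf space, and the leaf spaces in question do collapse.

By a theorem of Lytchak and Radeschi \cite{LR18}, the leaves are the level sets of finitely many \emph{basic} polynomials. The second result bounds their degrees.

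\begin{maintheorem}\label{T:degree}
For each $n$ there is $d(n)$ with the following property. If a closed singular Riemannian foliation of $\s^n$ has a principal leaf $L$ with $b_1(L)=0$ (equivalently, with $\pi_1(L)$ finite), then its algebra of basic polynomials is generated in degrees at most $d(n)$.
\end{maintheorem}

The hypothesis is needed: the circle action on $\s^3$ with weights $(1,m)$ requires generators of degree $m+1$. In codimension one a bound is due to M\"unzner \cite{Mun80}, and for representations of semisimple groups explicit bounds go back to Popov \cite{Pop81}. Cui \cite[Proposition 3.8]{Cui26} has a bound for the smallest Laplacian algebra containing a given polynomial, which depends on the degree of that polynomial.

We prove all the theorems for \emph{closed transnormal systems}, that is, without assuming that smooth vector fields span the leaves. In this class we obtain an analogue of the splitting of a compact group into its semisimple part and its center.

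\begin{maintheorem}\label{T:torus}
Let $\fol$ be a closed transnormal system on $\s^n$ with principal leaf $L$, and let $b=b_1(L)$. Then there are a closed transnormal system $\fol'$ on $\s^n$, whose principal leaf $L'$ has finite fundamental group, and an isometric action of $T^b$ on $\s^n/\fol'$, such that:
\begin{enumerate}
\item The leaves of $\fol$ are the preimages of the $T^b$-orbits.
\item Each leaf of $\fol$ is a smooth bundle over its orbit, whose fibers are leaves of $\fol'$.
\item $L$ is diffeomorphic to $T^b\times L'$.
\end{enumerate}
\end{maintheorem}

For instance, if $L$ is aspherical then $L'$ is a point, and $\fol$ is given by a linear torus action. Theorem \ref{T:degree} is deduced from Theorem \ref{T:torus} and the following a priori estimate, which is a counterpart of a bound of Knop \cite{Kno86} in invariant theory.

\begin{maintheorem}\label{T:tangent}
Let $\fol$ be a closed transnormal system of dimension $k$ on $\s^n$. Then there is a homogeneous polynomial $k$-vector field on $\R^{n+1}$ of degree at most $k$, which is tangent to the regular leaves and vanishes exactly on the singular ones.
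\end{maintheorem}

Theorem \ref{T:finite} has the following consequences, the second of which concerns arbitrary ambient manifolds.

\begin{maincorollary}\label{C:main}
The total Betti number of any leaf of a closed singular Riemannian foliation of $\s^n$, over any field, is bounded in terms of $n$. For a closed singular Riemannian foliation of a complete $n$-manifold, the fibers of the projection from a principal leaf to a nearby leaf have their components in a finite list depending only on $n$.
\end{maincorollary}

Our proof gives no value for $d(n)$. We also leave open whether the action in Theorem \ref{T:torus} lifts to $\s^n$, and whether the non-principal leaves of foliations with $b>0$ have finitely many diffeomorphism types.

Here is the plan of the paper. Section \ref{S:prelim} contains the background. In Section \ref{S:complex} we study the complexified leaves and prove Theorem \ref{T:tangent}. In Section \ref{S:pi1} we represent the first cohomology of a principal leaf by polynomials and prove Theorem \ref{T:torus}. Section \ref{S:finite} contains the proofs of Theorems \ref{T:finite} and \ref{T:degree} and of Corollary \ref{C:main}.

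\section{Preliminaries}\label{S:prelim}

\subsection{Transnormal systems and Laplacian algebras}

A \emph{closed transnormal system} $\fol$ on $\s^n$ is a partition into compact connected submanifolds, the leaves, such that a geodesic normal to one leaf is normal to every leaf it meets. Such geodesics are called horizontal. Closed singular Riemannian foliations are examples. We extend $\fol$ to $V=\R^{n+1}$ by homotheties. The leaves are equidistant. Those of maximal dimension are \emph{regular}, and the regular leaves with trivial holonomy are \emph{principal}. A function is \emph{basic} if it is constant on leaves.

A subalgebra $A\subseteq\R[V]$ is \emph{Laplacian} if $|x|^2\in A$ and $\Delta A\subseteq A$. It then contains $\langle\nabla f,\nabla g\rangle$ for all $f,g\in A$. Its \emph{fibers} are the common level sets of its elements. We use the following results from \cite{LR18,MR20,MR23}.
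\begin{enumerate}
\item The basic polynomials of $\fol$ form a Laplacian algebra $A$ whose fibers are the leaves. The degree-preserving, $L^2(\s^n)$-orthogonal projection $\Av:\R[V]\to A$ is given on each principal leaf by the mean value.
\item Every Laplacian algebra is graded and finitely generated. Its fibers are equidistant smooth submanifolds, and it contains every polynomial that is constant on them. If the fibers are connected, they form a closed transnormal system.
\end{enumerate}

\subsection{Holonomy maps}\label{SS:holonomy}

Let $A$ be a Laplacian algebra of transcendence degree $q$, and put $k=n+1-q$. Choose algebraically independent homogeneous $\sigma_1,\dots,\sigma_q\in A$. For $s\in\C^q$ define
\[
v_s=\sum_a s_a\nabla\sigma_a,\qquad \Phi_s(z)=\Psi(z,s)=z+v_s(z).
\]
These are polynomial maps on $V_\C=V\otimes\C$, to which we extend the inner product bilinearly. Note that the Gram matrix of the $\nabla\sigma_a$ is constant on each fiber.

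\begin{lemma}\label{L:lift}
Let $L\subset V$ be a fiber on which the $\nabla\sigma_a$ are independent. Then $\Phi_s(L)$ is a fiber for all small $s\in\R^q$, and every fiber equals $\Phi_s(L)$ for some $s\in\R^q$. In particular, if $L$ is connected, so are all fibers.
\end{lemma}

\begin{proof}
Fix a shortest path in the space of fibers from $L$ to a fiber $L_1$. By equidistance, it lifts to a segment of the same length through any given point of $L$ or of $L_1$. These segments are normal to $L$, and the derivatives of the $\sigma_a$ along them depend only on the path. So they all have the form $[y,\Phi_s(y)]$ with the same $s$, and $L_1=\Phi_s(L)$. For small $s$, the segment $[y,\Phi_s(y)]$ does project to a shortest path.
\end{proof}

From now on $A$ is the basic algebra of a closed transnormal system $\fol$, and $A_\C=A\otimes\C$. A rational function $f/g$ that is algebraic over $A_\C$ is constant on almost every leaf, because leaves are connected. It therefore equals $\Av(f\bar g)/\Av(g\bar g)$. Thus the fraction field of $A_\C$ is algebraically closed in $\C(V)$, and the general fiber of $V_\C\to\operatorname{Spec}A_\C$ is irreducible. Fix a non-zero homogeneous $\delta\in A$, divisible by the Gram determinant of the $\nabla\sigma_a$, such that all fibers in
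\[
V^\circ=\{z\in V_\C\mid\delta(z)\neq0\}
\]
are irreducible. We call them \emph{complex leaves}. They are smooth affine varieties of dimension $k$, with tangent space $H_z^\perp$, where $H_z$ is the span of the $\nabla\sigma_a(z)$. Points and leaves of $V\cap V^\circ$ are called \emph{generic}. Generic leaves have dimension $k$ and trivial holonomy. By Lemma \ref{L:lift} no leaf has larger dimension, so they are principal.

\begin{lemma}\label{L:hol}
Let $s\in\C^q$.
\begin{enumerate}
\item If $g\in A_\C$ then $g\circ\Phi_s\in A_\C$. For every polynomial $g$ one has $\Av(g\circ\Phi_s)=\Av(g)\circ\Phi_s$.
\item If $z\in V^\circ$, $v\in H_z$ and $\Pi=\C z+\C v$, then $\Pi\subseteq H_w$ for all $w\in\Pi\cap V^\circ$.
\item If $Z$ is a complex leaf and $\Phi_s(Z)$ meets $V^\circ$, then $\Phi_s$ is an isomorphism from $Z$ onto a complex leaf.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $g\in A$. By Lemma \ref{L:lift}, the coefficients of $g\circ\Phi_s$ as a polynomial in $s$ are constant on generic leaves. They thus equal their averages. Next, along a generic leaf $L$ choose an orthonormal normal frame $e_1,\dots,e_q$ consisting of fields $v_s$. If $\kappa$ is the mean curvature vector, then for any function $f$ and $y\in L$,
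\begin{equation}\label{E:laplace}
\Delta f(y)=\Delta_Lf(y)+\sum_a\partial_t^2\big|_{t=0}f(y+te_a)-\langle\kappa,\nabla f\rangle .
\end{equation}
Taking $f=\sigma_a$ shows that $\langle\kappa,\nabla\sigma_a\rangle$ is constant on generic leaves. So is the function
\begin{equation}\label{E:basic}
y\mapsto\langle v_s(y),\nabla\sigma_a(\Phi_{ts}(y))\rangle=\partial_t\,\sigma_a(\Phi_{ts}(y)).
\end{equation}
By the first variation formula, $\Phi_s|_L$ has constant Jacobian for small real $s$. This proves the identity for such $s$, and both sides are polynomial in $s$.

(2) The form $d\sigma_1\wedge\dots\wedge d\sigma_q$ at $\Phi_s(z)$ has zero wedge product with $v_s(z)$. This holds for real $(z,s)$ by transnormality, hence identically. By homogeneity $v\in H_w$. Also $w\in H_w$, because $|x|^2\in A$.

(3) By (1), $\Phi_s(Z)$ lies in one complex leaf. By (2), and since \eqref{E:basic} lies in $A_\C$, there is $s'$ with $v_s=-v_{s'}\circ\Phi_s$ on $Z$. Then $\Phi_{s'}\circ\Phi_s$ is the identity on $Z$. So $\Phi_s$ is a closed embedding between irreducible varieties of the same dimension.
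\end{proof}

\subsection{The Molino bundle}\label{SS:molino}

Suppose that $\fol$ is a regular foliation on a connected saturated open set $V_0$. It lifts to the bundle $\hat V\to V_0$ of orthonormal normal frames. The lifted leaves cover the leaves of $\fol$, and they are the fibers of an $\mathrm O(q)$-equivariant fiber bundle $\hat V\to W$. Passing to Borel constructions gives a bundle with fiber a principal leaf $L$, which up to homotopy is
\[
L\to V_0\to B=W\times_{\mathrm O(q)}\mathrm{EO}(q).
\]
See \cite{GGR15,KR22}.

\subsection{Three tools}\label{SS:tools}

A \emph{Nash manifold} is a smooth semialgebraic submanifold of Euclidean space; it is automatically analytic. Coste and Shiota \cite{CS92} proved that a semialgebraic family of Nash manifolds is piecewise trivial. That is, its base is a finite disjoint union of connected Nash manifolds, over each of which the family is a Nash manifold and a trivial Nash bundle.

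A smooth connected quasi-projective complex variety $Z$ has an \emph{Albanese morphism} $Z\to G$. Here $G$ is an extension of an abelian variety by a torus $(\C^*)^l$, and the morphism induces an isomorphism on $H^1(\,\cdot\,;\Z)$ \cite{Iit76}. A \emph{unit} is a morphism $Z\to\C^*$. It defines a class in $H^1(Z;\Z)$, which vanishes only if the unit is constant.

Gromov's almost flat manifold theorem holds for orbifolds, by Ghanaat and Ding \cite[Theorem 1.6 of the arXiv version]{Din11}; see also \cite{EB18}. Namely, a compact Riemannian orbifold for which $\max|{\sec}|\cdot\operatorname{diam}^2$ is small enough in terms of the dimension is a finite quotient of a nilmanifold. In positive dimension its orbifold fundamental group is therefore infinite.

\section{Complex leaves and the tangent distribution}\label{S:complex}

Let $\fol$ be a closed transnormal system, with the notation of Section \ref{SS:holonomy}. We first compare real and complex leaves. We then describe how a general horizontal line meets the singular leaves, and deduce Theorem \ref{T:tangent}.

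\subsection{The topology of complex leaves}

The next result is modeled on the theorem of Kempf and Ness \cite{KN79}. For $t\in\R$ write $\varepsilon_t(z)=\operatorname{Re}z+t\operatorname{Im}z$.

\begin{proposition}\label{P:core}
On a complex leaf $Z$, the critical set of $E(z)=\langle z,\bar z\rangle$ is its minimum set $\Lambda$, and the negative gradient flow retracts $Z$ onto $\Lambda$. For all but finitely many $t\in\R$ the set $\varepsilon_t(\Lambda)$ meets $V^\circ$. For such $t$, the map $\varepsilon_t$ is a diffeomorphism from $\Lambda$ onto a generic leaf, and any two of these diffeomorphisms differ by some $\Phi_s$ with $s$ real. If $Z$ contains a generic leaf $L$, then $\Lambda=L$.
\end{proposition}

\begin{proof}
A point $z=x+\ii v$ is critical exactly when $\bar z\in H_z$. Suppose this holds. The polynomial $t\mapsto\delta(x+tv)$ does not vanish at $\ii$, so $y_0=x+tv$ is generic for all but finitely many real $t$. Fix such a $t$. By Lemma \ref{L:hol}(2), $v=v_s(y_0)$ for some real $s$. Put
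\[
\Lambda=\Phi_{(\ii-t)s}(L_{y_0}).
\]
This set contains $z$, lies in $Z$ by Lemma \ref{L:hol}(1), and consists of critical points by Lemma \ref{L:hol}(2). Since $\varepsilon_{t'}\circ\Phi_{(\ii-t)s}=\Phi_{(t'-t)s}$ on $L_{y_0}$, it is a compact submanifold of real dimension $k$, and the maps $\varepsilon_t$ have the stated properties on it.

The Hessian of $E$ at $z$ has $T_z\Lambda$ in its kernel. If it were not positive definite on a complement, it would be non-positive on a real $(k+1)$-dimensional subspace of $T_zZ\cong\C^k$. Such a subspace contains a complex line, whereas $E$ is strictly plurisubharmonic. So the critical set is a union of non-degenerate manifolds of local minima. As $E$ is proper, their basins of attraction form a disjoint open cover of $Z$. Since $Z$ is connected, there is only one of them. Finally, real points are critical.
\end{proof}

\begin{corollary}\label{C:units}
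Let $L$ be a generic leaf and $\varphi$ a unit on the complex leaf containing it. If $\varphi|_L:L\to\C^*$ is null-homotopic, then $\varphi$ is constant. In any case $|\varphi|$ is constant on $L$.
\end{corollary}

\begin{proof}
The first claim holds because $H^1(Z;\Z)=H^1(L;\Z)$. For the second, apply the first to the unit $\varphi(z)\overline{\varphi(\bar z)}$.
\end{proof}

\subsection{The singular set}

Divide $d\sigma_1\wedge\dots\wedge d\sigma_q$ by the greatest common divisor of its coefficients. The result is a real homogeneous polynomial $q$-form $\eta$ whose complex zero set has codimension at least two. Let $\omega=*\eta$ be the dual $k$-vector field, and put
\[
u=\langle\eta,\eta\rangle,\qquad V_0=\{x\in V\mid\eta(x)\ne0\}.
\]

\begin{lemma}\label{L:regular}
The polynomial $u$ is basic, $V_0$ is the union of the regular leaves, and $\fol$ is a regular Riemannian foliation on $V_0$. Moreover, let $x$ be generic, $s\in\R^q$ and $t\in\C$. Then $\Psi$ is a submersion at $(x,ts)$, unless $t$ is real and $\Phi_{ts}(x)\notin V_0$.
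\end{lemma}

\begin{proof}
Since $u$ divides $\delta$, it is a unit on complex leaves. It is positive on generic leaves, hence constant on them by Corollary \ref{C:units}. So $u\in A$. On $V_0$ the distribution $\ker\eta$ is integrable of rank $k$, and the elements of $A$ are constant on its integral manifolds, by continuity. These integral manifolds are therefore the leaves.

The derivative $D=I+\nabla v_s(x)$ of $\Phi_s$ is symmetric, and $d\Psi$ has image $D(V_\C)+H_x$. The orthogonal space of this image is $\ker D\cap H_x^\perp$. So $\Psi$ is a submersion at $(x,s)$ exactly when $\Phi_s|_{L_x}$ has complex rank $k$ at $x$.

Let $L_1=\Phi_s(L)$ be a regular leaf, with $L$ generic. By Sard's theorem, $\Psi$ is a submersion at $(x,s)$ for some $x\in L$. Near $(x,s)$ the holomorphic $k$-vector $(\wedge^kD)\omega$ does not vanish, and it is proportional to $\omega\circ\Psi$. Composing with a local section of $\Psi$, we get $\omega=\lambda\omega'$ near $\Phi_s(x)$, where $\omega'$ has no zeros and $\lambda$ is holomorphic. As $\omega$ vanishes on no hypersurface, $\lambda$ has no zeros. Hence $L_1\subset V_0$.

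For the last claim, $I+t\nabla v_s(x)$ is invertible if $t$ is not real. If $t$ is real and $\Phi_{ts}(x)\in V_0$, then near $(x,tv_s(x))$ the linear automorphism $(y,v)\mapsto(y+v,v)$ maps the horizontal bundle of $V_0$ into itself. It is thus a local diffeomorphism of this bundle, and $\Psi$ is its composition with the bundle projection.
\end{proof}

Apply the Coste--Shiota theorem to the family of singular leaves. It divides $V\setminus V_0$ into finitely many connected saturated Nash manifolds $\Sigma$, which we call \emph{strata}. Each is a trivial bundle whose fibers are leaves. Write $q_\Sigma$ for the dimension of the base, and $m+1\geq2$ for the codimension of $\Sigma$ in $V$. We call $\Sigma$ a \emph{wall} if $q_\Sigma=q-1$. For a leaf $L_1\subset\Sigma$ and small $r>0$ consider the \emph{tube}
\[
S_r(L_1)=\{p+w\mid p\in L_1,\ w\in\nu_p\Sigma,\ |w|=r\}.
\]

\begin{lemma}\label{L:walls}
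One has $q_\Sigma\leq q-1$, with equality if $m=1$. The tubes around a wall are principal leaves.
\end{lemma}

\begin{proof}
By equidistance, the distance to $\Sigma$ is basic and the foot-point projection sends leaves into leaves. So the tubes are saturated. They are connected, have dimension $n-q_\Sigma=\dim L_1+m$, and fill an open set. Hence $k\leq n-q_\Sigma$, which is the inequality. If $m=1$, equality follows from $\dim L_1<k$. For a wall, a tube containing a generic point is a single leaf, by dimension. The other tubes are Hausdorff limits of these, so they are leaves too. The tubes form a locally trivial family, so their holonomy is trivial.
\end{proof}

The real part of the next lemma is familiar for singular Riemannian foliations, cf.\ \cite{LT10}.

\begin{lemma}\label{L:lines}
Let $X\subset V_\C$ be an algebraic set of codimension at least two. In each wall fix a semialgebraic subset of smaller dimension. Then for $(x,s)$ in an open dense subset of $V\times\R^q$, the line $\gamma(t)=x+tv_s(x)$ has the following properties.
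\begin{enumerate}
\item The real line meets $V\setminus V_0$ only in walls, away from the fixed subsets, and it is not tangent to them.
\item If $t\in\C$ and $\gamma(t)\in X$, then $t$ is real and $\gamma(t)$ lies on a wall.
\end{enumerate}
One may also require that $v_s(x)$ avoid a given algebraic hypersurface.
\end{lemma}

\begin{proof}
The pairs $(x,v)$ with $x$ generic and $v$ horizontal form a manifold of dimension $n+1+q$. By transnormality, those whose line meets $\Sigma$ have the form $(p-tv,v)$ with $p\in\Sigma$ and $v\perp T_pL_p$. Such triples $(p,v,t)$ form a semialgebraic set of dimension $n+2+q_\Sigma$. This is less than $n+1+q$ unless $\Sigma$ is a wall. For a wall, the dimension drops if $p$ is confined to a smaller set or $v$ to $T_p\Sigma$. This proves (1).

Consider the complex triples $(x,s,t)$ such that $\Psi$ is a submersion at $(x,ts)$. On this set $(x,s,t)\mapsto\Psi(x,ts)$ is a submersion, so the preimage of $X$ has codimension at least two. Its projection to the $(x,s)$-space thus lies in a proper algebraic subset. Now (2) follows from (1) and Lemma \ref{L:regular}. The last claim holds because $x\in H_x$, so that $(x,s)\mapsto v_s(x)$ is dominant.
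\end{proof}

\subsection{Proof of Theorem \ref{T:tangent}}

\begin{proof}
By Lemma \ref{L:regular}, it remains to show that $\deg\omega\le k$. Choose $\gamma(t)=x+tv$, with $v=v_s(x)$, as in Lemma \ref{L:lines} for $X=\{\omega=0\}$, and with $\omega(v)\neq0$. Then $\omega(\gamma(t))$ is a polynomial in $t$ of degree $\deg\omega$. Its only complex zeros occur where $\gamma$ crosses a wall.

These zeros are simple. Indeed, near a crossing point let $r$ be the distance to the wall $\Sigma$. Let $y_1,\dots,y_{q-1}$ be analytic coordinates on the base of $\Sigma$, pulled back by the foot-point projection. By Lemma \ref{L:walls}, the analytic form $dy_1\wedge\dots\wedge dy_{q-1}\wedge d(r^2)$ is a meromorphic multiple of $\eta$. The factor is holomorphic, since $X$ has codimension at least two. This form vanishes only to first order along $\gamma$, so the same holds for $\eta$.

Let $\xi_1,\dots,\xi_k$ be a basis of $T_xL_x$, and put
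\[
J(t)=d\Phi_{ts}(\xi_1)\wedge\dots\wedge d\Phi_{ts}(\xi_k).
\]
This is a non-zero polynomial of degree at most $k$, and $J=\lambda\cdot(\omega\circ\gamma)$ for a rational function $\lambda(t)$. At a wall, $\Phi_{ts}$ maps $L_x$ into a singular leaf, so $J$ vanishes. Hence $\lambda$ has no poles, and $\deg\omega\leq\deg J\leq k$.
\end{proof}

\section{Splitting off the torus}\label{S:pi1}

In this section we prove Theorem \ref{T:torus}. Fix a generic leaf $L$ and put $\Gamma=H^1(L;\Z)\cong\Z^b$. To each class in $\Gamma$ we attach a space of complex polynomials. For a representation, these are the semi-invariants with a given character.

\subsection{The fundamental group and the monodromy}

The next lemma is due to Galaz-Garc\'ia and Radeschi \cite{GGR15} for singular Riemannian foliations. We repeat their argument in our setting.

\begin{lemma}\label{L:pi1}
The base $B$ of the fibration $L\to V_0\to B$ is simply connected. The group $\pi_1(L)$ is generated by $\partial\pi_2(B)$ and by the fibers $c_j$ of tubes around the walls with $m=1$, transported to $L$. The kernel of $\pi_1(L)\to H_1(L;\Z)/\mathrm{torsion}$ is finite.
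\end{lemma}

\begin{proof}
Since $V$ is simply connected, transversality and Lemma \ref{L:walls} show that the $c_j$ normally generate $\pi_1(V_0)$. They lie in fibers, so $\pi_1(B)=1$ and $\pi_1(L)\to\pi_1(V_0)$ is onto. Each $c_j$ is the fiber of a circle bundle, so it generates a normal subgroup of $\pi_1(L)$. This gives the second claim.

The subgroup $\partial\pi_2(B)$ is central. By Fitting's theorem $\pi_1(L)$ is nilpotent, so each $c_j$ of infinite order is central. The torsion subgroup of $\pi_1(L)$ is therefore finite with abelian quotient.
\end{proof}

Since $\pi_1(B)=1$, the first cohomology of every principal leaf is canonically identified with $\Gamma$.

\begin{lemma}\label{L:monodromy}
This extends to identifications $H^1(Z;\Z)=\Gamma$ for all complex leaves $Z$, such that the isomorphisms in Lemma \ref{L:hol}(3) induce the identity.
\end{lemma}

\begin{proof}
First consider a map $\Phi_s$ between generic leaves, with $s$ real. After a perturbation, we may assume that the line $\gamma$ through a point of the first leaf satisfies Lemma \ref{L:lines}(1). While $\gamma$ stays in $V_0$, parallel transport of normal frames lifts $\Phi_{ts}$ to a fiber transport of the Molino bundle, which respects the identifications.

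Suppose that $\gamma(t_0)$ lies on a leaf $L_1$ in a wall $\Sigma$. Near $L_1$, the complement of $\Sigma$ is the product of a tube $S$ with a contractible space, and the slices are the leaves. Retracted to $S$, the maps $\Phi_{(t_0\pm\epsilon)s}$ differ up to homotopy by the fiberwise antipodal map. This involution acts trivially on the first cohomology of the base $L_1$ and of the fiber $\s^m$. Its action on $H^1(S;\R)$ is thus unipotent, hence trivial. This settles the real case.

For a complex leaf, define the identification by any of the diffeomorphisms $\varepsilon_t|_\Lambda$ in Proposition \ref{P:core}. By the real case, it does not depend on $t$. The set of $s\in\C^q$ for which $Z_s=\Phi_s(Z)$ lies in $V^\circ$ is connected and contains $0$. So it suffices to show that the automorphism of $\Gamma$ induced by $\Phi_s$ is locally constant in $s$.

Fix $s_0$. Let $\mu$ be the minimum of $E$ on $Z_{s_0}$, attained on $\Lambda$. Choose $t$ such that $\varepsilon_t(\Lambda)$ is generic, and a product neighborhood $U$ of this leaf consisting of generic leaves. By compactness, $\varepsilon_t$ maps $Z_s\cap\{E\leq\mu+\epsilon\}$ into $U$ for small $\epsilon$ and $s$ near $s_0$. For a loop $\ell$ in $\Lambda$ and $s$ near $s_0$, the loop $\ell_s=\Phi_s\Phi_{s_0}^{-1}\ell$ lies in this sublevel set. The gradient flow moves it into the minimum set without leaving the sublevel set. So the value of $\alpha\in\Gamma=H^1(U;\Z)$ on $\ell_s$ is its value on $\varepsilon_t(\ell_s)$, which is independent of $s$.
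\end{proof}

\subsection{Semi-invariants}

\begin{proposition}\label{P:units}
On a complex leaf $Z$, every $\alpha\in\Gamma$ is the class of a unit $\varphi_\alpha$, unique up to a constant factor.
\end{proposition}

\begin{proof}
Let $a:Z\to G_{ab}$ be the Albanese morphism followed by the projection to the abelian variety. We must show that $G_{ab}$ is a point. The map $\C^q\to\operatorname{Spec}A_\C$ sending $s$ to the image of $\Phi_s(Z)$ is an immersion at $0$, hence dominant and generically finite. So a general $z\in V_\C$ lies in $\Phi_s(Z)$ for exactly $l\geq1$ values $s_1,\dots,s_l$, which depend only on the complex leaf through $z$. The formula
\[
z\mapsto\sum_{j=1}^l a\big((\Phi_{s_j}|_Z)^{-1}(z)\big)
\]
defines a rational map $V_\C\dashrightarrow G_{ab}$. It is constant, because an abelian variety contains no rational curves. By Lemma \ref{L:monodromy}, its restriction to a general complex leaf induces the injective map $l\,a^*:H^1(G_{ab};\Z)\to\Gamma$. Hence $H^1(G_{ab};\Z)=0$.
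\end{proof}

On a generic leaf we normalize $\varphi_\alpha=e^{\ii\theta_\alpha}$, using Corollary \ref{C:units}. Suppose this leaf is a tube around a wall. Each of its normal spheres is Zariski dense in a complex affine quadric, which therefore lies in the complex leaf. The quadric is simply connected if $m\geq2$, and is $\C^*$ if $m=1$. So on each normal sphere,
\begin{equation}\label{E:wall}
\varphi_\alpha\text{ is constant if }m\geq2,\qquad\varphi_\alpha=ce^{\ii l\vartheta}\text{ if }m=1.
\end{equation}
Here $\vartheta$ is the angle, and the integer $|l|$ is the same on all normal circles of the tube. We put $l=0$ if $m\geq2$.

For $g\in\C[V]$, define $P_\alpha g$ on each generic leaf to be the $L^2$-orthogonal projection of $g$ onto the line $\C\varphi_\alpha$. Thus $P_0=\Av$.

\begin{proposition}\label{P:poly}
If $g$ is a homogeneous polynomial of degree $d$, then so is $P_\alpha g$. Moreover, $P_\alpha$ commutes with $\Delta$.
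\end{proposition}

\begin{proof}
We break the proof into steps.

\smallskip
\textbf{Step 1:} \emph{$P_\alpha g$ is rational.} On a complex leaf $Z'$, choose a polynomial $\tilde g$ that restricts to $g/\varphi_\alpha$, and consider $\varphi_\alpha\Av(\tilde g)$. On generic leaves this is $P_\alpha g$. Let $L$ be any generic leaf, with normalized volume $\mu_L$ and complex leaf $Z$. If $Z'=\Phi_s(Z)$, then $\varphi_\alpha\circ\Phi_s$ is a constant multiple of $\varphi_\alpha$ by Lemma \ref{L:monodromy}. By Lemma \ref{L:hol}(1), our function is given by
\begin{equation}\label{E:P}
(P_\alpha g)(\Phi_s(y))=\varphi_\alpha(y)\int_L\frac{g\circ\Phi_s}{\varphi_\alpha}\,d\mu_L,\qquad y\in Z.
\end{equation}
The right side is thus a regular function on $Z\times\C^q$ that is constant on the general fibers of the dominant map $\Psi:Z\times\C^q\to V_\C$. So it descends to a rational function. By \eqref{E:P}, this function is polynomial along horizontal lines through generic points. Taking radial lines shows that it is homogeneous of degree $d$. Write $P_\alpha g=f/h$, with $f$ and $h$ homogeneous and coprime.

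\smallskip
\textbf{Step 2:} \emph{$h$ does not vanish identically on a wall $\Sigma$.} Choose $p\in\Sigma$ such that $\delta h$ does not vanish identically on $p+\nu_p\Sigma$; this holds on an open dense set. The tubes $S_r(L_p)$ are then generic for small $r>0$. The radial maps between them are of the form $\Phi_s$, so they preserve the normalized volume and the line $\C\varphi_\alpha$. We may thus regard $\varphi_\alpha$ and the normalized volume $\mu$ as objects on the unit normal bundle of $\Sigma$ over $L_p$, independent of $r$. Letting $r\to0$ shows that $\mu$ is locally the product of a measure on $L_p$ and the round measure. For a unit vector $w\in\nu_p\Sigma$,
\[
(P_\alpha g)(p+rw)=\varphi_\alpha(p,w)\int g(p'+rw')\,\overline{\varphi_\alpha(p',w')}\,d\mu(p',w').
\]
By \eqref{E:wall}, the coefficient of $r^j$ in the integral vanishes unless $j-|l|$ is even and non-negative. Hence $P_\alpha g$ is a polynomial of degree at most $d$ on $p+\nu_p\Sigma$. The same is true at nearby points of $\Sigma$. Interpolating at finitely many points where $h\ne0$ shows that the coefficients depend analytically on $p$. So $f/h$ is holomorphic near $p$, and $h(p)\neq0$ by coprimality.

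\smallskip
\textbf{Step 3:} \emph{$h$ is constant.} Apply Lemma \ref{L:lines} to $X=\{f=h=0\}$ and to the zero sets of $h$ in the walls, and require $h(v_s(x))\neq0$. If $\deg h>0$, then $h\circ\gamma$ has a root $t\in\C$. It is also a root of $f\circ\gamma$, because the quotient is polynomial along $\gamma$. So $\gamma(t)\in X$. By the lemma, $\gamma(t)$ is then a point of a wall at which $h\neq0$, a contradiction.

\smallskip
\textbf{Step 4:} \emph{$P_\alpha$ commutes with $\Delta$.} By the coarea formula, the volume of $\s^n$ induces a constant multiple of $\mu_L$ on each generic leaf. So $P_\alpha$ is self-adjoint in $L^2(\s^n)$. It preserves degrees and commutes with multiplication by $|x|^2$. It therefore preserves the space $\mathcal H_d=(|x|^2\C[V]_{d-2})^\perp$ of harmonic polynomials of degree $d$. On each summand $|x|^{2j}\mathcal H_d$ of $\C[V]$, the Laplacian is a constant times division by $|x|^2$.
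\end{proof}

Let $A_\alpha$ be the image of $P_\alpha$. It consists of the polynomials that restrict to a multiple of $\varphi_\alpha$ on each generic leaf. Thus
\begin{equation}\label{E:graded}
A_0=A_\C,\quad A_\alpha A_\beta\subseteq A_{\alpha+\beta},\quad\overline{A_\alpha}=A_{-\alpha},\quad\Delta A_\alpha\subseteq A_\alpha.
\end{equation}

\begin{corollary}\label{C:harmonic}
On a generic leaf $L$, the function $\varphi_\alpha$ is the restriction of an element of $A_\alpha$, and the form $d\theta_\alpha$ is harmonic. A basis $\alpha_1,\dots,\alpha_b$ of $\Gamma$ gives a submersion
\[
\Theta=(\varphi_{\alpha_1},\dots,\varphi_{\alpha_b}):L\to T^b,
\]
whose fibers are connected and have finite fundamental group.
\end{corollary}

\begin{proof}
Extend $\varphi_\alpha$ to a polynomial $g$ and put $f=P_\alpha g$. Then $f|_L=\varphi_\alpha$. By \eqref{E:P} and \eqref{E:graded}, each term of \eqref{E:laplace} other than $\Delta_Lf$ is a constant multiple of $\varphi_\alpha$. Hence
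\[
\Delta_L\varphi_\alpha/\varphi_\alpha=\ii\Delta_L\theta_\alpha-|d\theta_\alpha|^2
\]
is constant. Integration gives $\Delta_L\theta_\alpha=0$. By polarization, the inner products of the $d\theta_{\alpha_j}$ are constant. These forms are independent in cohomology, hence at every point. So $\Theta$ is a fiber bundle. It is onto on $\pi_1$, with finite kernel by Lemma \ref{L:pi1}.
\end{proof}

\subsection{Proof of Theorem \ref{T:torus}}

\begin{proof}
By \eqref{E:graded}, $\bigoplus_\alpha A_\alpha$ is the complexification of a Laplacian algebra $A'\supseteq A$. Its fibers inside a generic leaf are the fibers of $\Theta$. By Corollary \ref{C:harmonic} and Lemma \ref{L:lift}, all its fibers are connected. They form a closed transnormal system $\fol'$ whose principal leaf $L'$ has finite fundamental group.

(1) The torus $T=\operatorname{Hom}(\Gamma,\s^1)$ acts on $A_\alpha$ by the character $\alpha$. This is an action on $A'$ by graded automorphisms commuting with $\Delta$. Choose a finite-dimensional $T$-invariant space of generators. It defines a polynomial map $\rho'$ from $\s^n$ to a representation of $T$, whose image is a copy of $\s^n/\fol'$. Since $\Theta$ is onto, $\rho'$ maps each generic leaf of $\fol$ onto a $T$-orbit. So $\rho'(\s^n)$ is invariant. As $(A')^T=A$, the preimages of the orbits are the leaves of $\fol$.

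The distance between the $\fol'$-leaves through $x$ and $y$ is the supremum of $f(x)-f(y)$ over all $f\in A'$ whose spherical gradient has norm at most $1$. To see this, convolve the distance from a leaf with non-negative polynomial zonal kernels approximating the identity. This preserves the Lipschitz bound. It also produces elements of $A'$, since $A'$ contains the harmonic components of its elements and is dense in the continuous basic functions. The squared norm of the spherical gradient is expressed through products, degrees and $\Delta$. So $T$ preserves this set of functions, and acts isometrically.

(2) Let $L_1$ be a leaf of $\fol$. By Sard's theorem, the smooth surjection from $L_1$ to the torus $\rho'(L_1)$ has a regular point. At its image $\bar x$ we get $d(\tau\bar x,\bar x)\leq C|\tau|$ for all $\tau\in T$ near the identity. By (1), this holds at every point of the orbit. By equidistance, the image of a small $\epsilon$-ball around any point of $L_1$ then contains a ball of radius comparable to $\epsilon$ in the torus. So the map is a submersion.

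(3) Let $\mathcal G$ be the identity component of the group of diffeomorphisms of $L$ that preserve the space of harmonic $1$-forms. Its elements fix each $d\theta_\alpha$, so they cover translations of $T^b$. This defines a homomorphism $\tau:\mathcal G\to T^b$. We show that $\tau$ is onto on $\pi_1$, using the generators in Lemma \ref{L:pi1}.

Give each fiber of $\hat V\to W$ the metric of the leaf that it covers. This bundle is locally trivialized by transport along short horizontal lines, together with the $\mathrm O(q)$-action. The action is isometric on fibers. Between generic leaves the transport is some $\Phi_s$, which preserves the forms $d\theta_\alpha$. By continuity, it preserves harmonic $1$-forms on all fibers. So the structure group of the bundle over $B$ preserves the space of harmonic $1$-forms, and $\partial:\pi_2(B)\to\pi_1(L)$ factors through $\pi_1(\mathcal G)$.

Now let $c_j$ be the fiber of a generic tube with $m=1$. If this circle bundle is not orientable, then $c_j$ is conjugate to its inverse, and so is trivial in $\pi_1(T^b)$. If it is orientable, rotation of the fibers preserves each $d\theta_\alpha$ by \eqref{E:wall}. After transport to $L$, this is a loop in $\mathcal G$ with orbit $c_j$. So $\tau$ is onto on $\pi_1$.

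Choose smooth loops $g_1,\dots,g_b$ in $\mathcal G$ that map to the standard basis of $\pi_1(T^b)$, and put $g(t)=g_1(t_1)\cdots g_b(t_b)$ for $t\in T^b$. Then $\tau\circ g$ is homotopic to the identity. With $L'=\Theta^{-1}(1)$, the map $(t,y)\mapsto g(t)y$ on $T^b\times L'$ trivializes the pullback of $\Theta$ by $\tau\circ g$. Hence $\Theta$ is a trivial bundle.
\end{proof}

\section{Finiteness}\label{S:finite}

We prove Theorem \ref{T:degree} by contradiction. Given a sequence of foliations, their basic polynomials of low degree define coarser foliations, whose generic leaves converge. Theorem \ref{T:tangent} bounds the curvature of the quotient of a coarse leaf by the fine leaves, and Section \ref{S:pi1} controls its fundamental group.

\begin{proof}[Proof of Theorem \ref{T:degree}]
The two hypotheses are equivalent by Lemma \ref{L:pi1}. Suppose that $\fol^i$ are closed transnormal systems satisfying them, whose basic algebras $A^i$ need generators of degrees tending to infinity. Let $\omega^i$ be the fields from Theorem \ref{T:tangent}, scaled to have norm one as polynomials. After passing to a subsequence, we may assume the following:
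\begin{itemize}
\item all $\fol^i$ have the same dimension $k$;
\item $\omega^i\to\omega^\infty\neq0$;
\item for each $j$, the degree $j$ parts of the $A^i$ converge in a Grassmannian of $\R[V]_j$.
\end{itemize}
The limits form a Laplacian algebra $A^\infty$, of transcendence degree $q_\infty$ say.

\smallskip
\textbf{Step 1:} \emph{The coarse algebras.} Choose a homogeneous system of parameters $\zeta_1,\dots,\zeta_{q_\infty}$ of $A^\infty$. Take $d\geq2n$ so large that these elements, and a set of generators of $A^\infty$, have degree at most $d$, and that the ideal $(\zeta_1,\dots,\zeta_{q_\infty})$ contains all degrees above $d$. Let $C^i\subseteq A^i$ be the subalgebra generated in degrees at most $d$.

Surjectivity of a linear map is an open condition. So for large $i$, the algebras $C^i$ and $A^i$ agree in degrees at most $2d$. In particular, $C^i$ contains $\Delta f$ and $\langle\nabla f,\nabla g\rangle$ for its generators $f,g$, and is thus Laplacian. It also contains $u^i=|\omega^i|^2$.

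For the same reason, approximations $\zeta^i_a\in C^i$ of the $\zeta_a$ generate an ideal containing the degrees $d+1,\dots,2d$. Every monomial of degree above $d$ in the generators has a factor in this range. So the ideal has finite codimension, and $C^i$ has transcendence degree at most $q_\infty$.

\smallskip
\textbf{Step 2:} \emph{Convergence of the coarse leaves.} Let $x\in V$ be a point with $\omega^\infty(x)\neq0$, at which the gradients of $A^\infty$ span a space of dimension $q_\infty$. Let $L^i\subseteq N^i$ and $N$ be the fibers of $A^i$, $C^i$ and $A^\infty$ through $x$. Since the generators converge, $N^i$ eventually lies in any given neighborhood of $N$.

We claim that $d(y,L^i)\to0$ for each $y\in N$. Otherwise, by equidistance, the $\fol^i$-leaves through $x$ and $y$ subconverge to disjoint compact sets. Choose a polynomial $g$ with $g>1$ on the first set and $g<0$ on the second. The $\fol^i$-averages of $g$ at $x$ and $y$ then eventually differ by at least $1$. But these averages converge to an element of $A^\infty$, which is constant on $N$. This proves the claim. Hence $L^i\to N$ in the Hausdorff distance, and $N$ is connected.

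Choose $q_\infty$ generators of $A^\infty$ whose gradients are independent at $x$, hence along $N$, and approximate them in $C^i$. In a fixed tubular neighborhood of $N$, the level set of these approximations through $x$ is a normal graph converging smoothly to $N$. By the bound on the transcendence degree, all of $C^i$ is constant on this connected graph. So the graph is $N^i$. By Lemma \ref{L:lift}, $C^i$ defines a closed transnormal system for all large $i$.

We may now choose $x$ again so that it is also generic for all these systems and for all $\fol^i$, since this excludes only countably many hypersurfaces.

\smallskip
\textbf{Step 3:} \emph{The group $\pi_1(N)$ is finite.} Let $\alpha\in H^1(N;\Z)=H^1(N^i;\Z)$. Corollary \ref{C:harmonic}, applied to $C^i$, gives a polynomial $f^i$ with $|f^i|^2\in C^i$ and $f^i|_{N^i}=e^{\ii\theta^i}$, where $d\theta^i$ is the harmonic representative of $2\pi\alpha$. Since $N^i\to N$ smoothly, these forms are uniformly bounded.

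On the other hand $|f^i|^2\in A^i$, so $f^i$ is a unit on the complex leaf of $\fol^i$ through $x$. As $b_1(L^i)=0$, Corollary \ref{C:units} shows that $f^i$ is constant on $L^i$. Now $L^i$ is $\epsilon_i$-dense in $N^i$ with $\epsilon_i\to0$. So $f^i:N^i\to\s^1$ is not onto for large $i$, and $\alpha=0$. By Lemma \ref{L:pi1} applied to $C^i$, the group $\pi_1(N^i)=\pi_1(N)$ is finite.

\smallskip
\textbf{Step 4:} \emph{Conclusion.} The function $u^i$ is constant on $N^i$, with value tending to $|\omega^\infty(x)|^2>0$. So $\fol^i$ restricts to a regular Riemannian foliation of $N^i$ with compact leaves. Its tangent distribution is defined by $\omega^i/|\omega^i|$, which converges smoothly near $N$. By O'Neill's formula, the orbifolds $N^i/\fol^i$ have uniformly bounded sectional curvature. Their diameters tend to zero by Step 2. Their orbifold fundamental groups are quotients of $\pi_1(N^i)$, hence finite. By the almost flat theorem of Section \ref{SS:tools}, they are points for large $i$.

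Thus the generic fibers of $C^i$ and $A^i$ have the same dimension. Being connected, they coincide. Each element of $A^i$ then equals its average with respect to $C^i$, so $A^i=C^i$. This contradicts the choice of the sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:finite}]
Consider the tuples of at most $\dim\R[V]_{\leq d(n)}$ homogeneous polynomials, of degree at most $d(n)$, that generate a Laplacian algebra. They form a semialgebraic set, because the condition involves only degrees up to $2d(n)$. Their non-empty level sets form a semialgebraic family of Nash manifolds. By the Coste--Shiota theorem, this family contains only finitely many diffeomorphism types.

Given $\fol$, let $\fol'$ be as in Theorem \ref{T:torus}. By Theorem \ref{T:degree}, which we proved for transnormal systems, all leaves of $\fol'$ belong to this family. The result now follows from Theorem \ref{T:torus}(2) and (3), since $b\leq n$.
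\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
A bundle over a torus of dimension at most $n$ has total Betti number at most $2^n$ times that of its fiber. This gives the first statement. By the Slice Theorem \cite{MR19}, the components in the second statement are principal leaves of closed singular Riemannian foliations of round spheres of dimension less than $n$. So Theorem \ref{T:finite} applies to them.
\end{proof}

\end{document}
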